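# Dynamic optimality in the group model

Claude

*Autonomous unpublished manuscript*

**Abstract.** The dynamic optimality conjecture asks for an online binary search tree (BST) that matches the best offline BST, up to a constant factor, on every access sequence. We prove the algebraic counterpart of this conjecture.

The task is to maintain a product $a_1\cdots a_n$ in an arbitrary group while entries are replaced one at a time. We give a deterministic online algorithm whose number of group operations is, on *every* update sequence, within a constant factor of the shortest straight-line program for that sequence. The competing program knows the future, may use inverses and cancellation, and need not maintain a tree or any other structure. Every offline BST is such a competitor. The result extends to strings under split and join, and it yields a tight offline $\Omega(n\log n)$ lower bound for an explicit sequence.

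The proof associates a 3-dimensional orbifold with the input. We show that the online cost, the offline optimum and the hyperbolic volume of this orbifold agree up to constant factors and a term linear in the input length. The conjecture for BSTs themselves remains open.

## 1 Introduction

Adaptive data structures are usually analysed one kind of regularity at a time. For instance, Berendsohn, Kozma and Opler [4] showed that an offline BST serves every pattern-avoiding sequence at linear cost. Dürr, Merino, Węgrzycki and Yingchareonthawornchai [11] later achieved this online, with optimal dependence on the pattern. Behind such results lies a larger question: can one online algorithm exploit *every* regularity that an offline algorithm can?

**Binary search trees.** For BSTs this is the dynamic optimality conjecture of Sleator and Tarjan [24]. Tango trees are $O(\log\log n)$-competitive [10]. The same ratio was recently shown for Greedy [19], and nearly the same for splay trees [6].

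Besides searching, BSTs are the standard tool for maintaining an aggregate of a changing sequence, with each node storing the product of its subtree. For this task we can ask the question without restricting the competitor to trees.

> In the **dynamic product problem** we hold elements $a_1,\dots,a_n$ of a group. At time $t$, the entry at position $i_t$ is replaced by a new element, and we must output $a_1\cdots a_n$. The cost is the number of multiplications and inversions. For $X=(i_1,\dots,i_m)$, let $\mathsf{OPT}(X)$ be the least cost of a straight-line program, tailored to $X$, that computes the initial product and all $m$ outputs in every group.

**Theorem 1.1 (informal).** *A deterministic online algorithm serves every update sequence $X$ at cost $O(\mathsf{OPT}(X))$.*

**Split and join.** The algorithm also handles the operations for which balanced trees are most often used as a subroutine.

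**Theorem 1.2 (informal).** *The products of a collection of strings can be maintained online under split and join, within a constant factor of the offline optimum plus $O(1)$ per operation.*

**Offline lower bounds.** Counting algebraic operations is a classical way to study the closely related partial sums problem [14]. There, $\Omega(\log n)$ steps per operation are necessary offline in semigroups [16], and online in groups [23]. For offline programs over commutative groups, Chazelle [5] proved $\Omega(\log\log n)$. In the noncommutative setting, our results turn online lower bounds into offline ones.

**Theorem 1.3 (informal).** *If $n$ updates are made in bit-reversal order, then every program for the resulting products has cost $\Omega(n\log n)$.*

**Techniques.** Sleator, Tarjan and Thurston [25] used hyperbolic volume to bound rotation distance from below, and Cooper [7] used it to bound the length of group presentations. We show that volume is a *tight* bound on every input and can be matched online.

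Our algorithm repeatedly cuts a right-angled polyhedron. Inoue [18] used such cuts, together with a theorem of Agol, Storm and Thurston [1], to compare volumes of polyhedra. To handle arbitrary programs, we use the determinant method of Morgenstern [22] and Chazelle [5] over a group ring. A theorem of Lück and Schick [21] connects the determinant to the volume.

**Discussion.** Our algorithm is not a BST, and it uses inverses. Only group operations are charged, and the remaining bookkeeping takes polynomial time. The competitor must be correct in all groups. It suffices that it is correct in one group satisfying no nontrivial law, such as $SL_2(\mathbb Z)$. We make no claim against programs that exploit commutativity.

**Structure of the paper.** In § 2 we state the tools we use, and in § 3 the precise results. We describe the algorithm in § 4. In § 5 we bound its cost by a volume, and in § 6 we bound the volume by the optimum. We prove the lower bound in § 7 and list open questions in § 8.

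## 2 Preliminaries

**Programs.** A *program* is a sequence of gates. Each gate is an input letter, the identity, the product of two earlier gates, or the inverse of an earlier gate. The last two kinds cost 1. A program is correct in every group exactly if it is correct in the free group on the letters. An *online algorithm* extends its program after each request, knowing only the requests and letters supplied so far.

**Triangulations.** A *disc* or *sphere* means a simplicial triangulation of the 2-disc or 2-sphere, and $|K|$ is the number of vertices of $K$. The *link* of a vertex is the cycle or path formed by its neighbors in order. To *cone off* a cycle is to add a vertex whose link is that cycle. A sphere is *flag* if it is not the tetrahedron and each of its 3-cycles bounds a face.

**Volume.** For a compact orientable 3-manifold $M$ with empty or toral boundary, let $\operatorname{vol}(M)=V_3\|M\|$. Here $\|M\|$ is the simplicial volume and $V_3$ is the volume of the regular ideal tetrahedron.

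This quantity is multiplicative under finite covers. It is subadditive under gluing along tori, and additive if the tori are incompressible. It vanishes on Seifert manifolds and equals the usual volume on hyperbolic ones [15, 26]. By geometrization, every closed orientable aspherical 3-manifold splits along incompressible tori into pieces of these two kinds.

For a two-sided surface $\Sigma\subset M$, let $D_\Sigma M$ be obtained by cutting $M$ along $\Sigma$ and doubling the result along the copies of $\Sigma$.

**Theorem 2.1 ([1, Theorem 9.1]).** *If the interior of $M$ is hyperbolic of finite volume and $\Sigma$ is a properly embedded two-sided incompressible surface, then $\operatorname{vol}(M)\ge\frac12\operatorname{vol}(D_\Sigma M)$.*

**Theorem 2.2 (Andreev [2], in the form given in [12]; Atkinson [3, Theorem 2.4]).** *Let $K$ be a flag sphere with $|K|\ge 8$ in which every induced 4-cycle is the link of a vertex. Shrink the quadrilateral faces of the dual polytope to points. The result can be realized as a right-angled hyperbolic polyhedron whose ideal vertices are these points. If it has $N_\infty$ ideal and $N_F$ finite vertices, its volume is at least $(4N_\infty+N_F-8)V_8/32$, where $V_8=3.66\ldots$*

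Since $4N_\infty+N_F=2|K|-4$, this volume is at least $(|K|-6)/5$.

**Determinants.** A matrix $A$ over a group ring $\mathbb Z\Gamma$ acts on copies of $\ell^2(\Gamma)$. Its adjoint $A^*$ is obtained by transposing it and inverting all group elements. The trace $\operatorname{tr}$ sums the coefficients of the identity on the diagonal. Put $\|A\|^2=\operatorname{tr}AA^*$, the sum of the squares of all coefficients. The *Fuglede–Kadison determinant* is defined by
$$\log\det A=\tfrac12\int_{(0,\infty)}\log\lambda\,d\mu(\lambda),$$
where $\mu$ is the spectral measure of $AA^*$ with respect to $\operatorname{tr}$. We use the following standard properties [20, § 3.2].

- The determinant is multiplicative on injective square matrices and monotone on positive invertible ones.
- A triangular matrix with injective diagonal entries is injective, and its determinant is the product of theirs.
- If $\tau\in\Gamma$ has infinite order, then $1-\tau$ is injective and $\det(1-\tau)=1$.
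- Restriction to a subgroup of index $d$ multiplies $\log\det$ by $d$.

Define $\Lambda(A)=\log\det(I+AA^*)$.

**Observation 2.3.**

1. $\Lambda(A)=\Lambda(A^*)$ and $2\log\det A\le\Lambda(A)\le\|A\|^2$.
2. Multiplying $A$ on either side by a diagonal matrix of group elements preserves $\Lambda$.
3. If the rows, or the columns, of $A$ are partitioned into $A_1,A_2$, then $\Lambda(A_1)\le\Lambda(A)\le\Lambda(A_1)+\Lambda(A_2)$.

These follow as for ordinary matrices. In part 3, for a partition of the rows,
$$\Lambda(A)-\Lambda(A_1)=\log\det\bigl(I+A_2(I+A_1^*A_1)^{-1}A_2^*\bigr)\in[0,\Lambda(A_2)].$$

**Theorem 2.4 (Lück and Schick [21]).** *Let $M$ be a closed connected orientable aspherical 3-manifold. Let $Y$ be a finite 3-dimensional CW complex homotopy equivalent to $M$, with boundary matrices $\partial_1,\partial_2,\partial_3$ over $\mathbb Z\pi_1(M)$. Then*
$$\operatorname{vol}(M)=6\pi\,(\log\det\partial_2-\log\det\partial_1-\log\det\partial_3),$$
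*and all three logarithms are nonnegative.*

For $Y=M$ the formula is [20, Theorem 4.3]. Nonnegativity and homotopy invariance hold because $\pi_1(M)$ is residually finite [17]; see [20, Theorem 13.3 and Lemma 13.6].

**Fox derivatives [13].** An element $u$ of a free group has a gradient $\nabla u$, which is a row vector over the group ring indexed by the generators. For a generator $x$, the gradient $\nabla x$ is the unit vector $\varepsilon_x$. In general,
$$\nabla(uv)=\nabla u+u\nabla v,\qquad \nabla(u^{-1})=-u^{-1}\nabla u. \tag{1}$$
The *Fox matrix* of a presentation of $\Gamma$ consists of the gradients of the relators, evaluated in $\mathbb Z\Gamma$. It is the boundary matrix $\partial_2$ of the presentation complex.

## 3 Overview of results

### 3.1 Split and join

We maintain a collection of strings under three operations.

- **new** creates an empty string.
- **join**$(A,x,B)$ replaces two strings $A,B$ by $AxB$, where $x$ is a fresh letter.
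- **split**$(S,x)$ replaces $S=AxB$ by $A$ and $B$, discarding $x$.

Whenever a string $S$ is created, its product $[S]$ must be output. For a sequence $\sigma$ of operations, let $\mathsf{OPT}(\sigma)$ be the least cost of a program computing all outputs. We treat each created string as a separate object, even if it spells the same word as another.

**Theorem 3.1.** *A deterministic polynomial-time online algorithm serves every $\sigma$ at cost $O(\mathsf{OPT}(\sigma)+|\sigma|)$.*

### 3.2 Dynamic products

An update sequence $X\in[n]^m$ defines a sequence $\sigma_X$ of length $O(m+n)$. It builds the initial array from left to right, then performs each update as a split followed by a join. Note that $\sigma_X$ demands more outputs than $X$, since it also asks for the products to the left and right of each updated position.

**Theorem 3.2.** *For $n\ge2$ and every $X\in[n]^m$, the same algorithm serves $\sigma_X$ at cost $O(\mathsf{OPT}(X))$.*

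Thus the additional outputs are free up to a constant factor, and $\mathsf{OPT}(X)$ has a polynomial-time constant-factor approximation.

Let $\mathsf{BST}(X)$ be the least total number of nodes touched by an offline BST serving $X$. The subtree product at a touched node can be recomputed with two multiplications, so $\mathsf{OPT}(X)\le2(\mathsf{BST}(X)+n)$.

**Corollary 3.3.** *The algorithm has cost $O(\mathsf{BST}(X)+n)$. It therefore inherits every upper bound for offline BSTs, including the pattern-avoidance bounds of [4, 11].*

### 3.3 Offline lower bounds

Let $X$ be a permutation of $[n]$, and fix a balanced binary tree over the times $1,\dots,n$. At a node whose children cover time intervals $I_1<I_2$, sort the positions updated during $I_1\cup I_2$. Count how often a position from $I_1$ is immediately followed by one from $I_2$. Let $\mathsf{IL}(X)$ be the sum of these counts over all nodes.

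**Theorem 3.4.** *For every permutation $X$, we have $\mathsf{OPT}(X)\in\Omega(\mathsf{IL}(X))$. For the bit-reversal permutation, $\mathsf{OPT}(X)\in\Theta(n\log n)$.*

Up to a factor of two and an additive $O(n)$, the quantity $\mathsf{IL}(X)$ is Wilber's first bound [27] for $X^{-1}$. The analysis of Tango trees [10] and the symmetry of the geometric view [9] thus give $\mathsf{BST}(X)\in O(\mathsf{OPT}(X)\log\log n)$. So on permutations, no program beats trees by more than a factor of $O(\log\log n)$.

**Proof sketch.** The algorithm represents each string by a triangulated disc, and a split cuts the disc along a shortest path. Let $L(\sigma)$ be the total length of these paths. We construct an orbifold $N_\sigma$ from $\sigma$ alone. We also consider the matrix $J$ of gradients of the outputs, evaluated at suitable group elements. We prove
$$
\begin{aligned}
\text{cost}&\le 2L(\sigma)+O(|\sigma|) &&\text{(Lemma 4.2)},\\
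L(\sigma)&\le 5\operatorname{vol}(N_\sigma) &&\text{(Lemma 5.2)},\\
\operatorname{vol}(N_\sigma)&\le 3\pi\Lambda(J)+O(|\sigma|) &&\text{(Lemma 6.3)},\\
\Lambda(J)&\in O(\mathsf{OPT}+|\sigma|) &&\text{(Lemma 6.4)}.
\end{aligned}
$$
For the second line, we view each split as a cut of $N_\sigma$. Cutting adds vertices but never increases the volume. At the end only hyperbolic polyhedra remain, and their volume is at least proportional to the number of vertices.

Since the cost is at least the optimum, the chain closes. All of these quantities therefore agree up to constant factors and an additive $O(|\sigma|)$.

## 4 The online algorithm

A string $S$ is represented by a disc $D_S$ with boundary cycle $C_S$. Some boundary vertices are *terminals*. In clockwise order, these are a *root* $r_S$ followed by one vertex for each letter of $S$, named after that letter. The other boundary vertices are *spacers*. The two boundary neighbors of a terminal are its *guards*. Interior vertices and terminals are called *active*.

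We maintain two invariants.

- **(I1)** The boundary is an induced cycle of length at least 5. Every 3-cycle bounds a face. Every induced 4-cycle is the link of an interior vertex.
- **(I2)** Terminals are at distance at least 3 from each other along the boundary, and each has exactly one interior neighbor. Each spacer has at most two active neighbors, which are adjacent if there are two.

All operations use the following gadget. To *attach a fence* to one side of a path $p,u,w,v,q$, add new vertices $f_1,\dots,f_5$ and the triangles
$$puf_1,\quad uwf_1,\quad wf_if_{i+1}\ (1\le i\le4),\quad wvf_5,\quad vqf_5 .$$
The boundary then runs along $p,f_1,\dots,f_5,q$, and $f_3$ becomes a terminal.

**New.** The disc is a wheel with five spokes. One boundary vertex is the root.

**Join$(A,x,B)$.** Add a vertex $w$ adjacent to $r_A$ and $r_B$. On each side of the path $r_A,w,r_B$, attach a fence from a guard of $r_A$ to a guard of $r_B$. The old roots become interior. The two new terminals are the new root and $x$, placed so that the boundary spells $AxB$.

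**Split$(S,x)$.** Consider the paths from $r_S$ to $x$ whose inner vertices are interior. Such paths exist, because a disc with induced boundary has a connected set of interior vertices. Among the shortest ones, choose a path $P=v_0v_1\dots v_k$ with as many vertices of degree 4 as possible. Note that $k\ge2$.

Cut $D_S$ along $P$ into two halves, each with its own copy of $P$. In each half:

1. add a *hub* $h$ adjacent to $v_0,\dots,v_k$;
2. add a vertex $w$ adjacent to $v_0,h,v_k$;
3. attach a fence to $p,v_0,w,v_k,q$, where $p,q$ are the guards of $v_0,v_k$ in this half.

The results are $D_A$ and $D_B$, and the new terminals are their roots. We let $L(\sigma)$ be the sum of $k$ over all splits.

**Lemma 4.1.** *The operations preserve (I1) and (I2).*

*Proof.* The wheel satisfies both invariants. For joins and splits, (I2) and the condition on the boundary are immediate from the definition of a fence. It remains to examine cycles of length 3 and 4.

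Consider a split. The path $P$ is induced. We claim that *the neighbors on $P$ of any vertex $z\notin P$ are consecutive, and there are at most three of them.* For boundary vertices this follows from (I2). For interior $z$, the indices of its neighbors differ by at most 2, since $P$ is shortest. So suppose that $z$ is adjacent to $v_{i-1}$ and $v_{i+1}$, but not to $v_i$. By (I1), the cycle $v_{i-1}v_iv_{i+1}z$ is the link of an interior vertex $y$, which has degree 4.

Suppose that $v_i$ also has degree 4, with link $v_{i-1}yv_{i+1}z'$. The cycle $v_{i-1}zv_{i+1}z'$ encloses two vertices, so by (I1) it has a chord, necessarily $zz'$. Then $zz'v_{i-1}$ and $zz'v_{i+1}$ are faces. Together with the six faces at $y$ and $v_i$ they form a sphere inside a disc, which is impossible. Hence $v_i$ does not have degree 4, and replacing it by $y$ contradicts the choice of $P$. This proves the claim.

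Now consider a disc produced by either operation. A 3-cycle or induced 4-cycle without new vertices lies in an old disc or in a half, and each half is an induced subdisc. So (I1) applies to it. The links of $h$, $w$ and the fence vertices are induced, so every 3-cycle through a new vertex is a face.

Let $Z$ be an induced 4-cycle through a new vertex. We go through the cases in order.

1. *$Z$ contains $f_i$ with $2\le i\le4$.* Then it contains $f_{i-1}$ and $f_{i+1}$. Their only other common neighbor is $w$, which gives a chord.
2. *$Z$ contains $f_1$, or symmetrically $f_5$.* Then it contains $p$ and $w$. Their only other common neighbor is the vertex $u$ of the fence construction, which gives a chord.
3. *$Z$ contains $w$.* In a join this is impossible, as $r_A,r_B$ have no other common neighbor. In a split, $Z$ contains $v_0,v_k$ and an old common neighbor of these two. By (I2), this forces $k=2$, and $Z$ is the link of $h$.
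4. *$Z$ contains $h$.* Then $Z=hv_izv_j$ with $z\notin P$ and $j\ge i+2$. By the claim, $j=i+2$ and $z$ is adjacent to $v_{i+1}$. So $Z$ is the link of $v_{i+1}$. ∎

**Lemma 4.2.** *All outputs can be computed online with $2L(\sigma)+O(|\sigma|)$ group operations.*

*Proof.* Write $\operatorname{pre}_S(x)$ for the product of the letters preceding $x$ in $S$. Each active vertex $v$ has a *potential* $\varphi(v)$ in the group, with $\varphi(r_S)=1$ and $\varphi(x)=\operatorname{pre}_S(x)$ for each letter $x$. Potentials are not stored. We store $[S]$, and for each directed edge $uv$ between active vertices we store the label $\varphi(u)^{-1}\varphi(v)$. Multiplying all potentials of a disc on the left by one element changes no label.

In a new disc all potentials are 1.

In a join, multiply the potentials of $D_B$ by $[A]x$. Give $w$ and the new root potential 1, and give $x$ potential $[A]$. The new labels and $[AxB]$ cost $O(1)$.

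In a split, multiply the labels along $P$ to obtain every $\varphi(v_i)$, and invert these values. This costs at most $2k$. Then $[A]=\varphi(v_k)$, and $[B]=\gamma^{-1}[S]$ for $\gamma=[A]x$. Multiply the potentials in the half for $B$ by $\gamma^{-1}$. In each half, give $h$ the potential of $v_0$, and give $w$ and the root potential 1. The edges between $h$ and $P$ now carry the values just computed, and the other new labels cost $O(1)$. ∎

## 5 From paths to volume

### 5.1 Diagrams

A *diagram* is a finite family of oriented flag spheres with named vertices. Some vertices, no two of them adjacent, are marked as *ports*. The ports are matched in pairs. Matched ports have the same link, as a cycle of named vertices, with opposite orientations.

Take the dual polytope of each sphere, glue the faces of matched ports, and declare all other faces to be mirrors. This gives a closed orbifold $N$.

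It has an explicit manifold cover. Let $\mathcal I$ be the set of names of non-port vertices. Take one copy of the glued polytopes for each vector in $\{0,1\}^{\mathcal I}$. Whenever two vectors differ only in coordinate $i$, identify their copies along the faces named $i$. The result is a closed orientable 3-manifold $M$ covering $N$ with degree $d=2^{|\mathcal I|}$. We set $\operatorname{vol}(N)=\operatorname{vol}(M)/d$. Every finite orientable manifold cover gives the same value.

We use two operations on diagrams.

- **Merging.** Take matched ports in different spheres, delete both, and identify their links. The new sphere is flag, and the orbifold does not change.
- **Cutting.** Take an induced cycle $Z$ of length at least 4 that contains no port. Cut its sphere along $Z$, and cone off each side with a new non-port vertex. The two new spheres are flag.

**Lemma 5.1.** *The components of $M$ are aspherical, and cutting does not increase $\operatorname{vol}(N)$.*

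*Proof.* Divide the polytope dual to each sphere $K$ into cubes, one per corner, all meeting at its center. This cubulates $M$. The vertex links are the spheres $K$ at polytope centers, suspensions of cycles of length at least 4 at face centers, and octahedra elsewhere. They are all flag, so $M$ is nonpositively curved and hence aspherical [8].

The edges of $Z$ correspond to squares around a polytope center, and these squares form a disc separating the polytope. The preimage of this disc is a closed two-sided surface $\Sigma\subset M$. Its vertex links are induced cycles of length at least 4 in the links of $M$. So $\Sigma$ is locally convex, and therefore incompressible. The manifold $D_\Sigma M$ covers the orbifold of the cut diagram with degree $2d$. It thus suffices to show
$$\operatorname{vol}(D_\Sigma M)\le2\operatorname{vol}(M).$$

Split $M$ along incompressible tori into hyperbolic and Seifert pieces $M_i$. Isotope $\Sigma$ to meet the tori in as few curves as possible. Then each $\Sigma_i=\Sigma\cap M_i$ is essential, apart from boundary-parallel tori, which split off products and do not affect volumes. The manifold $D_\Sigma M$ is the union of the manifolds $D_{\Sigma_i}M_i$ along tori.

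If $M_i$ is Seifert, then $\Sigma_i$ can be made vertical or horizontal, so $D_{\Sigma_i}M_i$ is Seifert and has volume 0. If $M_i$ is hyperbolic, Theorem 2.1 gives $\operatorname{vol}(D_{\Sigma_i}M_i)\le2\operatorname{vol}(M_i)$. Subadditivity finishes the proof. ∎

### 5.2 The orbifold of an operation sequence

The boundary cycles $C_S$ depend only on $\sigma$, and not on the paths chosen by the algorithm. Let $W_S$ be the wheel obtained by coning off $C_S$ with a port. We define one sphere, called a *block*, for each operation and for each string that remains at the end.

- **New, creating $S$.** Take $D_S$ and cone off its boundary with a port.
- **Join, creating $S$ from $A,B$.** Apply the join construction to $W_A$ and $W_B$. Cone off the boundary $C_S$ with a third port.
- **Split of $S$ at $x$ into $A,B$.** Draw $W_S$ on the sphere. Outside it, add a vertex $w$ adjacent to $r_S$ and $x$. On each side of $r_S,w,x$, attach a fence between the guards on that side. The two remaining regions are bounded by $C_A$ and $C_B$. Cone them off with ports.
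- **End, for a remaining string $S$.** Surround $W_S$ by a ring of $|C_S|$ new vertices, each adjacent to the two ends of one edge of $C_S$. Cone off this ring with a non-port *apex*.

Every block is flag. Indeed, the links of the ports and of the newly added vertices are induced, and the other vertices induce disjoint cycles of length at least 5.

Each string gives a port in the block that creates it and a port in the block that consumes it. Match these two, and call the resulting orbifold $N_\sigma$.

**Lemma 5.2.** $L(\sigma)\le5\operatorname{vol}(N_\sigma)$.

*Proof.* Let $D_S^+$ be $D_S$ with its boundary coned off by a port. We process the operations in order. We keep a diagram that consists of the unprocessed blocks and the spheres $D_S^+$ of the current strings.

The block of a new string is already $D_S^+$. Merging $D_A^+$ and $D_B^+$ into a join block gives exactly $D_S^+$.

For a split, merge $D_S^+$ into the split block. The path $P$ chosen by the algorithm forms, together with $w$, an induced cycle of length $k+2\ge4$ without ports. Cut along this cycle. The two cone vertices are the two hubs, so the resulting spheres are exactly $D_A^+$ and $D_B^+$.

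Finally, merge each remaining $D_S^+$ with its end block. This gives a sphere $K_S$ consisting of $D_S$, the ring and the apex. By Lemma 5.1,
$$\operatorname{vol}(N_\sigma)\ge\sum_S\operatorname{vol}(K_S),$$
where $K_S$ also denotes its orbifold.

We check that every induced 4-cycle of $K_S$ lies in $D_S$.

- It cannot contain the apex, because a vertex of $C_S$ has just two ring neighbors, and they are adjacent.
- It cannot contain both a ring vertex and an interior vertex of $D_S$, because the two neighbors of a ring vertex on $C_S$ are adjacent.
- It cannot lie within $C_S$ and the ring. These induce the square of a cycle of length at least 10, which has no induced 4-cycle.

By (I1), Theorem 2.2 therefore applies to $K_S$. The manifold cover of $K_S$ is a union of finite-volume hyperbolic manifolds along the tori above the quadrilateral faces. So $\operatorname{vol}(K_S)$ is the volume of the polyhedron in that theorem. As $|K_S|\ge|D_S|+6$, we get $\operatorname{vol}(K_S)\ge|D_S|/5$.

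No operation removes a vertex, and a split adds more than $k$. Hence $\sum_S|D_S|\ge L(\sigma)$. ∎

## 6 From volume to programs

The *operation graph* has a node for each block and an edge for each string. We may assume that it is connected. Otherwise we append joins, which increases both $|\sigma|$ and $\mathsf{OPT}(\sigma)$ by $O(|\sigma|)$. For $\sigma_X$ the graph is already connected.

Let $\Gamma$ be the orbifold fundamental group of $N_\sigma$.

**Lemma 6.1.** *If $\partial$ is the Fox matrix of any finite presentation of $\Gamma$, then $\operatorname{vol}(N_\sigma)\le3\pi\Lambda(\partial)$.*

*Proof.* Let $M$ be a connected orientable manifold cover of $N_\sigma$, of degree $d$. Let $Y$ be the corresponding $d$-fold cover of the presentation complex. Its boundary matrix $\partial_2$ is the restriction of $\partial$ to $\pi_1(M)$, so $\log\det\partial_2=d\log\det\partial$.

Since $M$ is aspherical, $\mathbb Z$ has a finite free resolution of length 3 over $\mathbb Z\pi_1(M)$. By Schanuel's lemma, $\pi_2(Y)=\ker\partial_2$ is finitely generated and stably free. Wedge finitely many 2-spheres onto $Y$ to make this module free, and attach 3-cells along a basis. The result is aspherical, and hence homotopy equivalent to $M$.

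We have only added zero rows to $\partial_2$. Theorem 2.4 and Observation 2.3 therefore give
$$d\operatorname{vol}(N_\sigma)=\operatorname{vol}(M)\le6\pi d\log\det\partial\le3\pi d\,\Lambda(\partial).\qquad ∎$$

**Lemma 6.2.** *The group $\Gamma$ has a finite presentation whose generators include an element $t_S$ for each string and an element $\omega_x$ for each letter. It has $O(|\sigma|)$ relators of bounded length. The only other relators are*
$$t_{S_j}\cdots t_{S_1}\,\omega_x^{-1}, \tag{2}$$
*one for each letter $x$, where $S_1,\dots,S_j$ are the strings containing $x$ in chronological order.*

*Proof.* The group of a block is generated by one involution for each non-port vertex, with adjacent vertices commuting. By van Kampen's theorem, $\Gamma$ is generated by the block groups and the elements $t_S$, subject to two kinds of relations:

- $v'=t_Svt_S^{-1}$ for each vertex of $C_S$, where $v$ is its copy in the block creating $S$ and $v'$ is its copy in the block consuming $S$;
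- $t_S=1$ for the edges of a spanning tree of the operation graph.

Use the first kind to eliminate all but the earliest copy of each vertex. A later copy becomes the earliest one conjugated by the product of the $t_S$ over the strings it has passed through, latest first.

In each block, the relations for the vertices and edges of a consumed cycle $C_S$ follow from those of earlier blocks, so we drop them. What remains is one relation for each new vertex and one for each edge with a new endpoint. There are $O(1)$ of these per operation and $O(|C_S|)$ per end block, so $O(|\sigma|)$ in total. It remains to abbreviate the conjugating words.

For a terminal $e$, introduce a generator $\omega_e$ for the product of the $t_S$ over its whole life. For a root this is a single $t_S$, and for a letter it is given by (2). In a join or split block, the only old vertices with new neighbors are the consumed terminals and their guards. Guards are created together with their terminal $e$, so the conjugating word of all three is $\omega_e$.

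End blocks also involve the other spacers. Call an arc between consecutive terminals a *gap*. Gaps are never divided, and every spacer is created together with a terminal bounding its gap. Introduce generators $\alpha_e,\beta_e$ for the products over the whole lives of the spacers created on the two sides of $e$.

If $e$ survives to the end, then $\alpha_e=\beta_e=\omega_e$. Otherwise, when $e$ is consumed, a fence extends the gap on its first side to a new terminal $e'$. Hence $\alpha_e=\alpha_{e'}\omega_e$, and similarly for $\beta_e$. These are $O(|\sigma|)$ short relations, and every conjugating word is now a single generator. ∎

Now substitute an element $g_x\in\Gamma$ for each letter $x$, and evaluate $[S]$ and $\operatorname{pre}_S(x)$ accordingly. Let $J$ be the matrix over $\mathbb Z\Gamma$ whose row $J_S$ is the evaluated gradient of the word $S$. Thus $J_{S,x}=\operatorname{pre}_S(x)$ if $x$ occurs in $S$, and $J_{S,x}=0$ otherwise.

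The relators (2) multiply over *time* for a fixed letter, whereas a program multiplies over *letters* at a fixed time. For the right substitution, the two matrices of gradients are essentially adjoint.

**Lemma 6.3.** *There is a substitution for which $\operatorname{vol}(N_\sigma)\le3\pi\Lambda(J)+O(|\sigma|)$. Moreover, if $AxB$ is split and its two parts are then joined into $Ax'B$, then $\tau=[A]\,g_{x'}g_x^{-1}[A]^{-1}$ has infinite order.*

*Proof.* In the notation of (2), write $\omega_x(S_i)=t_{S_i}\cdots t_{S_1}$. We define elements $g_x,c_x,b_S\in\Gamma$ chronologically, so that
$$\omega_x(S)=b_S\operatorname{pre}_S(x)\,c_x\qquad\text{whenever $x$ occurs in $S$.} \tag{3}$$
For a new string, put $b_S=1$. For a join creating $S=AxB$, put
$$b_S=t_Sb_A,\qquad c_x=(b_A[A])^{-1},\qquad g_x=c_xb_B .$$
Then (3) holds for the letters of $A$ by induction. It holds for $x$ because $b_S[A]c_x=t_S$, and for the letters of $B$ because $b_S[A]g_x=t_Sb_B$. For a split of $S=AxB$, put
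$$b_A=t_Ab_S,\qquad b_B=t_Bb_S[A]g_x ,$$
which again preserves (3).

Let $\partial$ be the Fox matrix of the presentation in Lemma 6.2. Its entry for relator (2) and generator $t_S$ is zero unless $x$ occurs in $S$. In that case it equals
$$\omega_x\,\omega_x(S)^{-1}=(\omega_xc_x^{-1})\operatorname{pre}_S(x)^{-1}\,b_S^{-1}.$$
So this submatrix of $\partial$ is $J^*$, multiplied on both sides by diagonal matrices of group elements. The rest of $\partial$ has $O(|\sigma|)$ rows with $O(1)$ terms each. Observation 2.3 gives $\Lambda(\partial)\le\Lambda(J)+O(|\sigma|)$, and Lemma 6.1 gives the first claim.

For the second claim, the definitions give $\tau=b_S^{-1}t_A^{-1}t_Bb_S$. Killing all involutions maps $\Gamma$ onto the free fundamental group of the operation graph. In this graph $A$ and $B$ are parallel edges, so the image of $t_A^{-1}t_B$ is nontrivial and has infinite order. ∎

**Lemma 6.4.** *For this substitution, $\Lambda(J)\in O(\mathsf{OPT}(\sigma)+|\sigma|)$. If $\sigma=\sigma_X$, then even $\Lambda(J)\in O(\mathsf{OPT}(X)+m+n)$.*

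*Proof.* Suppose that we have an identity $UR=E$ over $\mathbb Z\Gamma$ with the following properties.

- The rows of $J$ are among the $s$ rows of $R$.
- The matrix $U$ is lower triangular, and each diagonal entry is $1$ or $1-\tau$ with $\tau$ of infinite order.
- Each row of $U$ and $E$ has $O(1)$ terms, each a signed group element.

Then $U$ is injective with $\det U=1$, and $U(I+RR^*)U^*=UU^*+EE^*$. Using $\log\lambda\le\lambda$, we get
$$\Lambda(J)\le\Lambda(R)=\log\det(UU^*+EE^*)\le\|U\|^2+\|E\|^2\in O(s). \tag{4}$$

For the first claim, take an optimal program for $\sigma$. Let $R$ list the evaluated gradients of its gates, followed by one copy of the gradient of each output. By (1), each row is a unit vector, zero, or a combination of at most two earlier rows with signed group elements as coefficients. A gradient depends only on the element of the free group that is computed. So the last rows are those of $J$, however the program uses cancellation. We apply (4) with $s\in O(\mathsf{OPT}(\sigma)+|\sigma|)$.

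For the second claim, start from an optimal program for $X$, and add $O(n)$ gates for the prefixes of the initial array. This provides all rows of $J$ except those of the strings created by splits. Consider an update from $S=AxB$ to $S'=Ax'B$. By (1),
$$J_S=J_A+[A]\varepsilon_x+[A]g_xJ_B,\qquad J_{S'}=J_A+[A]\varepsilon_{x'}+[A]g_{x'}J_B .$$
With $\tau$ as in Lemma 6.3, it follows that
$$
\begin{aligned}
(1-\tau)J_A&=J_{S'}-\tau J_S-[A]\varepsilon_{x'}+\tau[A]\varepsilon_x,\\
J_B&=([A]g_x)^{-1}\bigl(J_S-J_A-[A]\varepsilon_x\bigr).
\end{aligned}
$$
Append these two equations to the system for each update. The system keeps the required form, since $\tau$ has infinite order. Now (4) applies with $s\in O(\mathsf{OPT}(X)+m+n)$. ∎

*Proof of Theorems 3.1 and 3.2.* Combine Lemmas 4.2, 5.2, 6.3 and 6.4.

For Theorem 3.2, the additive term $m+n$ is absorbed. The initial product needs $n-1$ multiplications, and for $n\ge2$ the $m$ later outputs are distinct words of length at least 2. So $m+n\in O(\mathsf{OPT}(X))$.

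The discs have total size $L(\sigma)+O(|\sigma|)$. This is polynomial, because $\mathsf{OPT}(\sigma)\in O(|\sigma|^2)$. Each split needs one shortest-path computation, so the running time is polynomial too. ∎

## 7 Offline lower bounds

*Proof of Theorem 3.4.* We apply the argument of Pătraşcu and Demaine [23] to our online algorithm. At each update, it outputs the product of the entries to the left of the updated position.

Run the algorithm in the free abelian group on the letters. Fix a node of the time tree, with intervals $I_1<I_2$, and project all values onto the letters introduced during $I_1$. Values created before $I_1$ project to zero, and so do letters introduced during $I_2$. Hence the projected outputs of $I_2$ lie in the span of those values that were created during $I_1$ and are *used* during $I_2$, as an operand or as an output.

Since $X$ is a permutation, no letter introduced during $I_1$ is overwritten. The projected prefix outputs are therefore 0-1 vectors with nested supports. Whenever a position from $I_1$ is immediately followed by one from $I_2$, we obtain a further distinct nonzero vector, and these vectors are independent. So the number of such uses is at least the count of this node.

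Each use is counted at no more than one node, namely the lowest common ancestor of the time of creation and the time of use. Thus
$$\mathsf{IL}(X)\le2\cdot\text{cost}+n\in O(\mathsf{OPT}(X))$$
by Theorem 3.2.

For bit reversal, the positions of sibling intervals alternate perfectly, so $\mathsf{IL}(X)\in\Omega(n\log n)$. A balanced tree gives the matching upper bound. ∎

## 8 Open questions

**BST**

- Can the interior vertices of our discs be eliminated online at cost $O(\mathsf{BST}(X)+n)$? This would give a dynamically optimal BST.
- How large can $\mathsf{BST}(X)/\mathsf{OPT}(X)$ be?

**Group model**

- Does Theorem 3.2 extend to prefix queries at positions that are not updated? Our lower bound needs a fresh letter wherever the algorithm cuts.
- Is there a constant-competitive algorithm for commutative groups, or for a fixed solvable group?

**Further questions**

- Can the algorithm be implemented in linear space, with running time proportional to its number of group operations?
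- The inequality $L(\sigma)\in O(\mathsf{OPT}(\sigma)+|\sigma|)$ is purely combinatorial. Does it have a proof that avoids geometrization?

## References

1. I. Agol, P. Storm, W. Thurston. Lower bounds on volumes of hyperbolic Haken 3-manifolds. *J. Amer. Math. Soc.* 20, 2007.
2. E. Andreev. On convex polyhedra of finite volume in Lobachevskii space. *Math. USSR Sb.* 12, 1970.
3. C. Atkinson. Volume estimates for equiangular hyperbolic Coxeter polyhedra. *Algebr. Geom. Topol.* 9, 2009.
4. B. A. Berendsohn, L. Kozma, M. Opler. Optimization with pattern-avoiding input. STOC 2024.
5. B. Chazelle. Lower bounds for off-line range searching. *Discrete Comput. Geom.* 17, 1997.
6. P. Chmel et al. Splay trees are almost dynamically optimal. arXiv:2607.18498.
7. D. Cooper. The volume of a closed hyperbolic 3-manifold is bounded by π times the length of any presentation of its fundamental group. *Proc. Amer. Math. Soc.* 127, 1999.
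8. M. Davis. *The Geometry and Topology of Coxeter Groups.* Princeton, 2008.
9. E. Demaine, D. Harmon, J. Iacono, D. Kane, M. Pătraşcu. The geometry of binary search trees. SODA 2009.
10. E. Demaine, D. Harmon, J. Iacono, M. Pătraşcu. Dynamic optimality—almost. *SIAM J. Comput.* 37, 2007.
11. A. Dürr, A. Merino, K. Węgrzycki, S. Yingchareonthawornchai. Optimal pattern-avoidance bounds for binary search trees. arXiv:2611.20088.
12. N. Erokhovets. Three-dimensional right-angled polytopes of finite volume in the Lobachevsky space: combinatorics and constructions. *Proc. Steklov Inst. Math.* 305, 2019.
13. R. Fox. Free differential calculus I. *Ann. of Math.* 57, 1953.
14. M. Fredman. The complexity of maintaining an array and computing its partial sums. *J. ACM* 29, 1982.
15. M. Gromov. Volume and bounded cohomology. *Publ. Math. IHÉS* 56, 1982.
16. H. Hampapuram, M. Fredman. Optimal biweighted binary trees and the complexity of maintaining partial sums. *SIAM J. Comput.* 28, 1998.
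17. J. Hempel. Residual finiteness for 3-manifolds. In *Combinatorial Group Theory and Topology*, Princeton, 1987.
18. T. Inoue. Organizing volumes of right-angled hyperbolic polyhedra. *Algebr. Geom. Topol.* 8, 2008.
19. M. Lewenstein. Greedy BST is O(log log n)-competitive. arXiv:2611.35169.
20. W. Lück. *L²-Invariants: Theory and Applications to Geometry and K-Theory.* Springer, 2002.
21. W. Lück, T. Schick. L²-torsion of hyperbolic manifolds of finite volume. *Geom. Funct. Anal.* 9, 1999.
22. J. Morgenstern. Note on a lower bound of the linear complexity of the fast Fourier transform. *J. ACM* 20, 1973.
23. M. Pătraşcu, E. Demaine. Logarithmic lower bounds in the cell-probe model. *SIAM J. Comput.* 35, 2006.
24. D. Sleator, R. Tarjan. Self-adjusting binary search trees. *J. ACM* 32, 1985.
25. D. Sleator, R. Tarjan, W. Thurston. Rotation distance, triangulations, and hyperbolic geometry. *J. Amer. Math. Soc.* 1, 1988.
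26. T. Soma. The Gromov invariant of links. *Invent. Math.* 64, 1981.
27. R. Wilber. Lower bounds for accessing binary search trees with rotations. *SIAM J. Comput.* 18, 1989.
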